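\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title{On pluricanonical embeddings of 3-folds outside rigid rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Bp}{{\mathbf B}_+}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{op}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that there is a universal integer $m_0$ with the following property. On the canonical model $Z$ of any $3$-fold of general type, $|mK_Z|$ separates points and tangent vectors for all $m\geq m_0$, outside the non-Gorenstein points and finitely many rational curves. None of these curves lies in the singular locus of $Z$. The main step is a universal lower bound for the canonical degrees of all surfaces, moving curves, non-rational curves and curves of singularities.
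\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\bC$. By Hacon-McKernan \cite{HM06}, Takayama \cite{Ta06} and Tsuji \cite{Ts06}, the $m$-canonical map $\varphi_m$ of an $n$-fold of general type is birational once $m\geq r_n$, where $r_n$ depends only on $n$. Much more is known about birationality in dimension three. One has $r_3\leq 57$ by Chen-Chen \cite{EXPIII} and Chen \cite{Chen18}, and the volume bound $1/1680$ of \cite{EXPIII} was recently replaced with the optimal $1/420$ by Bie-Du-Yu \cite{BDY}. Todorov \cite{To07} showed that $\varphi_5$ is birational when the volume is large, and Chen-Ding \cite{CD25} showed that $K^3\geq 86$ is enough.

These theorems describe $\varphi_m$ only at general points. For surfaces, Bombieri \cite{Bo73} proved that $\varphi_5$ embeds the whole canonical model. For $3$-folds, effective base point freeness depends on the Cartier index, which is unbounded, and it gives no uniform control even on the fixed part of $|mK|$. Uniform bounds for fixed parts were studied by Liu-Xie \cite{LXie}, who obtained one for $\frac12$-lc surfaces and showed that none exists for all klt surfaces.

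\begin{question}
Which part of a $3$-dimensional canonical model is embedded by a pluricanonical map of universally bounded degree?
\end{question}

There are two evident obstructions. A point whose index does not divide $m$ is a base point of $|mK|$, and a curve $\Gamma$ with $m(K\cdot\Gamma)<1$ is either contracted or contained in the base locus. We show that curves of the second kind are very special, and that they and the non-Gorenstein points are the only obstructions.

\begin{thm}\label{degree}
There is a universal constant $c>0$ such that the following holds for the canonical model $Z$ of every $3$-fold of general type.
\begin{enumerate}
\item Every irreducible surface $Y\subset Z$ satisfies $(K_Z^2\cdot Y)\geq c$.
\item Only finitely many irreducible curves $\Gamma\subset Z$ satisfy $(K_Z\cdot\Gamma)<c$.
\item Each curve in $(2)$ is rational and is not contained in $\Sing Z$.
\end{enumerate}
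\end{thm}

\begin{thm}\label{main}
There is a universal integer $m_0$ with the following property. Let $Z$ be as above, and let $U\subset Z$ be the complement of the finitely many non-Gorenstein points and of the curves in Theorem \ref{degree}$(2)$. Then, for all $m\geq m_0$, the system $|mK_Z|$ is free on $U$ and separates the points and the Zariski tangent vectors of $U$.
\end{thm}

In particular $|mK_Z|$ has no fixed part, and $\varphi_m$ is an immersion at the generic point of every surface, of every non-rational curve and of every curve of singularities. No assumption is made on the volume or on the index. We do not compute $c$ or $m_0$. On a minimal model, we do not exclude fixed components which are contracted to points of $Z$ (see Corollary \ref{minimal} and Problem \ref{problem}).

Let us describe the argument. The difficulty is that a surface $Y\subset Z$ may be rigid, uniruled and arbitrarily singular. Let $T$ be its strict transform on a resolution $V$. We study the minimal models of $(V,tT)$ as $t$ varies. The gap theorem for minimal log discrepancies, due to Jiang \cite{Ji21} and sharpened by Liu-Xiao \cite{LXiao}, shows that $T$ is not contracted for $t<1/13$. On these models its multiplicities are at most $2/t$. The Hodge index theorem then reduces the first two parts of Theorem \ref{degree} to a lower bound for one restricted volume.

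If this volume is very small, we choose $t$ so that all intersection numbers along the surface are very small. Bend and break and Bogomolov's inequality bound its intersection with $c_2$ from below. We then average Reid's Riemann-Roch formula against weights for which every point of large index contributes positively. This bounds the indices along the surface, which is a contradiction. The use of differences of Reid's formula along a divisor comes from the work of Shokurov and Kawakita (see \cite{Kk15}), and its combination with an inequality for $c_2$ goes back to Miyaoka and Kawamata.

For curves of singularities, a vanishing theorem restricts how a curve of small degree passes through points of high index. A valuation adapted to the curve, in the spirit of Reid's criterion \cite[Theorem 4.6]{Re87}, then determines the sign of each local contribution to the degree.

Section 2 contains the general lemmas. Surfaces and moving curves are treated in Sections 3 and 4, and the remaining curves in Section 5. The proofs are completed in Section 6.

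\section{Preliminaries}

\subsection{Notations and conventions}
A \emph{canonical model} is a projective $3$-fold with canonical singularities and ample canonical divisor. It is Gorenstein outside a finite set. We abbreviate ``$\bQ$-factorial terminal'' to \emph{QFT}, and follow \cite{KM98} for singularities of pairs. We write $\Bp$ for the augmented base locus and $\Vol_{V|T}$ for the restricted volume. Intersection numbers on a normal surface are those of Mumford. A \emph{moving curve} on a surface is a general member of a covering family of irreducible curves. For a real number $x$, $\{x\}$ is its fractional part and $\|x\|$ is its distance to $\bZ$. The constants implied by $O(\cdot)$ are universal.

We use the following known results.

\begin{enumerate}
\item[(A)] \cite{Ji21,LXiao} If the minimal log discrepancy of a normal $\bQ$-Gorenstein $3$-fold is less than $1$, then it is at most $12/13$.

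\item[(B)] \cite[Corollary 5.2]{Ka88}, \cite{Ka93} At a terminal $3$-fold point of index $r>1$, every $\bQ$-Cartier Weil divisor is locally linearly equivalent to a multiple of $K$, and some divisor over the point has discrepancy $1/r$.

\item[(C)] \cite[Theorem 10.2]{Re87} For a Weil divisor $D$ on a projective QFT $3$-fold,
$$\chi(D)=\chi(\OO)+\tfrac1{12}D(D-K)(2D-K)+\tfrac1{12}(D\cdot c_2)+\sum_Q c_Q(i_Q).$$
Here $Q$ runs over the basket, $D\sim i_QK$ near the corresponding point, and for $Q$ of type $\frac1r(1,-1,u)$ the function $c_Q$ has period $r$ and satisfies
$$c_Q(i+1)-c_Q(i)=-\frac{r^2-1}{12r}+\frac r2\Big\{\frac{iu}r\Big\}\Big(1-\Big\{\frac{iu}r\Big\}\Big).$$

\item[(D)] \cite{MM86}, \cite[Theorem 9.0.2]{SB92} Let $S$ be a normal projective surface, $A$ an ample and $P$ a nef $\bQ$-Cartier $\bQ$-divisor. If the maximal slope $\mu$ of $T_S$ with respect to $A$ is positive, then $S$ is covered by rational curves $G$ with $(P\cdot G)\leq 4(P\cdot A)/\mu$.

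\item[(E)] \cite[Theorem 5.1]{Lan04} For a rank $3$ bundle on a nonsingular projective surface, with slopes taken with respect to a nef and big divisor $H$,
$$H^2(6c_2-2c_1^2)\geq-9(\mu_{\max}-\mu)(\mu-\mu_{\min}).$$

\item[(F)] \cite{Kk15} A canonical $3$-fold point which is the center of a crepant divisor has index at most $6$.

\item[(G)] \cite[Corollary 1.4.5]{BCHM} Let $Z$ be a normal divisor in a normal variety $W$, with $K_W+Z$ being $\bQ$-Cartier and with zero different. If $Z$ is canonical, then every exceptional divisor whose center meets $Z$ has log discrepancy at least $1$ for $(W,Z)$.
\end{enumerate}

\subsection{Technical preparation}
The first lemma is a standard consequence of the method of Angehrn and Siu.

\begin{lem}\label{AS}
For each $c>0$ there is an integer $m(c)$ with the following property. Let $U$ be a Gorenstein open subset of a canonical model $Z$. Assume that $(K_Z^{\dim W}\cdot W)\geq c$ for every subvariety $W$ of positive dimension meeting $U$. Then, for $m\geq m(c)$, $|mK_Z|$ is free on $U$ and separates its points and tangent vectors.
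\end{lem}

\begin{proof}
Let $B\equiv\lambda K_Z$ be effective, $m>\lambda+1$, and $\pi:V\to Z$ a log resolution. The subsheaf
$$\pi_*\OO_V\big(K_V+\lceil\pi^*((m-1)K_Z-B)\rceil\big)\subset\OO_Z(mK_Z)$$
has no $H^1$ by the Kawamata-Viehweg vanishing theorem. On $U$ it equals $\mathcal J(B)\otimes\OO_Z(mK_Z)$.

By \cite[Theorems 6.4 and 6.5]{Ko97}, there is an integer $l=l(c)$ such that each $x\in U$ is an isolated non-klt point of some $B\equiv lK_Z$. Given two points of $U$, one can moreover arrange that one is an isolated non-klt point and the other is non-klt. Hence $|mK_Z|$ is free and injective on $U$ for $m\geq l+2$.

Let $\mathfrak a$ be the base ideal of the members of $|(l+2)K_Z|$ through $x$. Its zero set in $U$ is $\{x\}$. Let $B$ be $4/5$ times the sum of five general such members. On $U$ we have $\mathcal J(B)=\mathcal J(\mathfrak a^4)\subset\mathfrak a^2$ by Skoda's theorem \cite[Section 9.6]{La04}. So $m(c)=4l+10$ works.
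\end{proof}

The next estimate is independent of the index. It is a form of Northcott's inequality for the first Hilbert coefficient (compare \cite{Han}).

\begin{lem}\label{mult}
Let $X$ be a QFT $3$-fold, $Y$ a prime divisor and $t>0$. If $(X,tY)$ is canonical, then $\mult_pY\leq 2/t$ for every closed point $p\in Y$.
\end{lem}

\begin{proof}
We work near $p$. Take a resolution $\pi:\hat X\to X$ which is an isomorphism outside $p$ and satisfies $\mathfrak m_p\OO_{\hat X}=\OO(-E)$. A general element of $\mathfrak m_p$ defines a normal surface, whose strict transform $H\sim-E$ is nonsingular. Put $E_1=E|_H$. A second general element gives an injection $\OO_H\to\OO_H(-E_1)$, whose cokernel has support finite over $X$. Thus $h^1(\OO_H(-E_1))\leq h^1(\OO_H)$, and
$$\chi(\OO_{E_1})=1+h^1(\OO_H(-E_1))-h^1(\OO_H)\leq 1.$$
By adjunction, $2\chi(\OO_{E_1})=-E_1\cdot(E_1+K_H)=(K_{\hat X/X}\cdot E^2)$.

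Let $\hat Y$ be the strict transform of $Y$. We have $t(\pi^*Y-\hat Y)\leq K_{\hat X/X}$. Since $-E$ is $\pi$-nef, $(E^2\cdot F)\geq0$ for every exceptional prime divisor $F$. Therefore
\[\mult_pY=-(E^2\cdot\hat Y)=E^2\cdot(\pi^*Y-\hat Y)\leq 2/t.\qedhere\]
\end{proof}

For integers $r\geq2$ and $i$, the Fourier series of the second Bernoulli polynomial gives
$$\psi_r(i):=\Big\{\frac ir\Big\}^2-\Big\{\frac ir\Big\}+\frac16-\frac1{6r^2}=\frac1{\pi^2}\sum_{k\geq1,\ r\nmid k}\frac{\cos(2\pi ki/r)}{k^2}.$$
In the notation of (C),
\begin{equation}\label{diff}
c_Q(a)-c_Q(a+j)=\frac r2\sum_{l=0}^{j-1}\psi_r((a+l)u).
\end{equation}
These sums have no definite sign, but a suitable average of them does.

\begin{lem}\label{kernel}
Fix an integer $J\geq1$ and put $M=(8J)!$. There are $\gamma>0$ and a finitely supported probability measure $w$ on $\bZ$ with the following property. For $r\geq2$, $\gcd(u,r)=1$ and $1\leq j\leq J$, the number
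$$\Sigma=\sum_aw(a)\sum_{l=0}^{j-1}\psi_r((a+l)u)$$
is zero if $r\mid M$, and is at least $\gamma$ otherwise.
\end{lem}

\begin{proof}
For an integer $N$, let $w$ be the symmetric probability measure with Fourier transform
$$\hat w(\theta)=\cos^{2N}(\pi\theta)\,F(\theta),\qquad F(\theta)=\Big(\frac{\sin\pi M\theta}{M\sin\pi\theta}\Big)^2.$$
With $\theta_k=ku/r$, we have
$$\Sigma=\frac1{\pi^2}\sum_{r\nmid k}\frac{\hat w(\theta_k)}{k^2}\sum_{l=0}^{j-1}\cos(2\pi l\theta_k).$$
If $r\mid M$, all terms vanish. Assume $r\nmid M$, so that $r>8J$. When $\|\theta_k\|\leq1/(4J)$, the inner sum is at least $1$. The other terms add up to at least $-\frac J6\cos^{2N}(\pi/(4J))$.

There is $k\leq2M$ with $r\nmid k$, $\|\theta_k\|\leq1/(8J)$ and $F(\theta_k)\geq M^{-4}$. Indeed, if $r\leq2M$, take $ku\equiv1\pmod r$ and use $|\sin(\pi M/r)|\geq2/r$. If $r>2M$, Dirichlet's theorem gives $k\leq2M$ with $\|\theta_k\|\leq1/(2M)$, and then $F(\theta_k)\geq4/\pi^2$. Hence
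$$\Sigma\geq\frac{\cos^{2N}(\pi/(8J))}{4\pi^2M^6}-\frac J6\cos^{2N}(\pi/(4J)),$$
which is positive when $N$ is large in terms of $J$.
\end{proof}

\section{The canonical degree of a surface (Part I: auxiliary models)}

\subsection{Set-up}\label{setup}
Let $Z$ be a canonical model and $X\to Z$ a crepant QFT model. Fix an irreducible surface in $Z$ and denote its strict transform on $X$ by $Y$. Take a resolution $V\to X$ on which the strict transform $T$ of $Y$ is nonsingular. Set
$$D_t=K_V+tT,\qquad\alpha=\sup\{s\mid D_{-s}\text{ is big}\}>0.$$
Since $T$ is not contracted on $Z$, we have $T\not\subset\Bp(D_0)$.

\begin{lem}\label{survive}
For $-\alpha<t<1/13$, we have $T\not\subset\Bp(D_t)$.
\end{lem}

\begin{proof}
The numbers $t$ with $T\not\subset\Bp(D_t)$ form an open interval containing $0$. If $0<s<\alpha$, then for some $s'>s$ the divisor $D_{-s'}$ is $\bQ$-linearly equivalent to an effective divisor not containing $T$. As $D_{-s}$ is a convex combination of $D_0$ and $D_{-s'}$, the interval contains $-s$.

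Let $\tau>0$ be the right end of the interval, and assume $\tau<1$. The pair $(V,\tau T)$ is terminal and $D_\tau$ is big, so it has a log canonical model $W$ by \cite{BCHM}. Since $T\subset\Bp(D_\tau)$, the divisor $T$ is contracted on $W$. Thus $W$ has no boundary and is $\bQ$-Gorenstein. On a common resolution,
$$p^*D_\tau=q^*K_W+F,$$
where $F\geq0$ is the negative part of the Zariski decomposition. The asymptotic order of $D_t$ along $T$ is continuous and vanishes for $0\leq t<\tau$, so $F$ does not contain $T$. Hence $T$ has discrepancy $-\tau$ over $W$, and every other divisor has non-negative discrepancy. By (A), $\tau\geq1/13$.
\end{proof}

On $(-\alpha,1/13)$ define $\beta(t)=\Vol_{V|T}(D_t)^{1/2}$. By \cite[Section 4.5]{LM09}, $\beta$ is positive and concave, and
\begin{equation}\label{integral}
\beta(0)^2=(K_X^2\cdot Y),\qquad K_X^3=3\int_{-\alpha}^0\beta(s)^2\,ds.
\end{equation}

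For rational $0<t\leq1/28$, run a minimal model program for $(V,tT)$. It does not contract $T$, so its output $(X_t,tY_t)$ is a terminal pair and $X_t$ is QFT. Let $S$ be the normalization of $Y_t$, and let $P$ be the pull-back to $S$ of the semiample divisor $K_{X_t}+tY_t$. Then $P^2=\beta(t)^2$.

\subsection{Moving curves}

\begin{prop}\label{moving}
Every moving curve $G$ on $S$ satisfies
$$(P\cdot G)\geq\min\big\{1/2,\ \beta(t)\sqrt{t/2}\big\}.$$
\end{prop}

\begin{proof}
\textbf{Case I} - the image of $G$ misses $\Sing X_t$.

The numbers $k=(K_{X_t}\cdot G)$ and $y=(Y_t\cdot G)$ are integers. By Lemma \ref{survive}, both $K_{X_t}$ and $K_{X_t}+\frac1{14}Y_t$ are $\bQ$-linearly equivalent to the sum of an ample divisor and an effective divisor not containing $Y_t$. Thus $k\geq1$ and $k+y/14>0$. It follows that $k+ty\geq(1-14t)k\geq1/2$.

\medskip
\textbf{Case II} - the image of $G$ contains a point $p\in\Sing X_t$.

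Fix a resolution $\tilde S\to S$ on which the maximal ideals of the finitely many singular points of $X_t$ become invertible. Write $\mathfrak m_p\OO_{\tilde S}=\OO(-E)$, so that $-E^2=\mult_pY_t\leq2/t$ by Lemma \ref{mult}. Write the pull-back of $G$ as $\tilde G+\Theta$, with $\tilde G$ the strict transform. The Cauchy-Schwarz inequality for exceptional cycles gives
$$1\leq(\tilde G\cdot E)^2=(\Theta\cdot E)^2\leq\Theta^2E^2.$$
Since $\tilde G$ moves, $G^2=\tilde G^2-\Theta^2\geq t/2$. The Hodge index theorem now gives $(P\cdot G)^2\geq\beta(t)^2t/2$.
\end{proof}

\section{The canonical degree of a surface (Part II: the restricted volume)}

Keep Set-up \ref{setup} and put $b=\beta(1/28)$. The core of the paper is the following statement.

\begin{prop}\label{volume}
The number $b$ is bounded below by a universal positive constant.
\end{prop}

In Subsections \ref{choice}--\ref{indices} we assume that $b$ is smaller than a suitable universal constant, and derive a contradiction.

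\subsection{The choice of the model}\label{choice}
Since $\beta$ is positive and concave on $[0,1/14]$, on $I=[1/56,1/28]$ we have $b/2\leq\beta\leq2b$, and the one-sided derivatives of $\beta$ are $O(b)$. By finiteness of minimal models \cite[Corollary 1.1.5]{BCHM}, $I$ is a finite union of intervals in whose interiors $X_t$ may be taken to be constant. There $\beta(t)^2=(K_{X_t}+tY_t)^2\cdot Y_t$, so
$$(K_{X_t}+tY_t)\cdot Y_t^2=\beta\beta',\qquad Y_t^3=\beta'^2+\beta\beta''.$$
The total decrease of $\beta'$ on $I$ is $O(b)$. Hence there is a rational $t$, interior to one of these intervals, with $\beta''(t)=O(b)$. Fix it and write $X'=X_t$, $Y'=Y_t$, $K=K_{X'}$. Then
\begin{equation}\label{small}
(K^2\cdot Y'),\quad(K\cdot Y'^2),\quad Y'^3\quad\text{are all } O(b^2).
\end{equation}
By Proposition \ref{moving},
\begin{equation}\label{curves}
(P\cdot G)\geq b/22\quad\text{for every moving curve }G\text{ on }S.
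\end{equation}

\subsection{The second Chern class}

\begin{lem}\label{c2}
The number $(c_2(X')\cdot Y')$ is bounded below by a universal constant.
\end{lem}

\begin{proof}
\textbf{Step 1.} We bound the slopes with respect to $P$. In this step we may ignore finitely many points of $S$.

Apply (D) and \eqref{curves}, and let the ample class tend to $P$. This gives $\mu_{\max}(T_S)\leq O(b)$, and in particular $-(K_S\cdot P)\leq O(b)$. Let $\nu:S\to X'$ be the natural map and $C\geq0$ the conductor, so that $K_S+C=\nu^*(K+Y')$. By \eqref{small}, the numbers $(K_S\cdot P)$, $(C\cdot P)$ and $\mu_{\max}(\Omega_S)$ are all $O(b)$.

The kernel of $\nu^*\Omega_{X'}\to\Omega_S$ has rank one and class $\nu^*K-K_S+R$, where $R$ is the divisor of the torsion sheaf $\Omega_{S/X'}$. Transversally to a curve, $Y'$ is a plane curve germ. A branch of multiplicity $e$ contributes $e-1$ to $R$ and at least $e(e-1)$ to $C$. Hence $0\leq R\leq C$, and the kernel has degree $O(b)$. So $\mu_{\max}(\nu^*\Omega_{X'})\leq O(b)$. As $\nu^*\Omega_{X'}$ has degree $O(b^2)$, all its Harder-Narasimhan slopes are $O(b)$.

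\medskip
\textbf{Step 2.} Let $\mathcal X\to X'$ be the Deligne-Mumford stack of local index one covers. It has isolated hypersurface singularities. Thus $\Omega_{\mathcal X}$ is locally the cokernel of $df:\OO\to\OO^4$, and has Chern classes as a perfect complex. A very ample divisor on $X'$ can be moved off the singular points, so $c_2(\Omega_{\mathcal X})$ and $c_2(X')$ define the same linear form on divisor classes.

Choose a nonsingular projective surface $S'$, generically finite of some degree $d$ over $S$, with a lift $g:S'\to\mathcal X$. After blowing up, the ideal of the partial derivatives of $f$ pulls back to $\OO(-\Xi)$, where $\Xi$ is contracted in $S$. Put $\mathcal F=g^*\Omega_{\mathcal X}$. The pull-back of $df$ is still injective, so
$$c_2(\mathcal F)=d\,(c_2(X')\cdot Y').$$
The torsion of $\mathcal F$ is $\OO_\Xi(\Xi)$, up to a numerically trivial twist, and the quotient $\mathcal E$ is locally free of rank $3$. Since $(g^*K\cdot\Xi)=0$,
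$$c_1(\mathcal E)^2=d(K^2\cdot Y')+\Xi^2,\qquad c_2(\mathcal F)=c_2(\mathcal E)-\Xi^2.$$
The Harder-Narasimhan filtration commutes with generically finite pull-back. So the slopes of $\mathcal E$ for the pull-back $H$ of $P$ are $O(db)$, while $H^2\geq db^2/4$. By (E),
$$c_2(\mathcal F)\geq\tfrac d3(K^2\cdot Y')-\tfrac23\Xi^2-O(d).$$
The lemma follows from $\Xi^2\leq0$ and \eqref{small}.
\end{proof}

\subsection{The local indices}\label{indices}

\begin{proof}[Proof of Proposition \ref{volume}]
Let $p\in Y'$ have index $r>1$. By (B), take a divisor $E$ over $p$ with discrepancy $1/r$, and an integer $j'$ such that $Y'+j'K$ is Cartier at $p$. Then $j_p=r\ord_E(Y')$ is a positive integer congruent to $j'$ modulo $r$. Since $(X',tY')$ is canonical, $j_p\leq1/t$. Thus
$$Y'\sim-j_pK\ \text{ near }p,\qquad1\leq j_p\leq56.$$
Take $M$, $\gamma$ and $w$ from Lemma \ref{kernel} with $J=56$. For $a$ in the support of $w$, set
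$$\mathcal Q_a=\OO_{X'}(aK)/\OO_{X'}(aK-Y').$$
Both $\mathcal Q_a$ and $\mathcal Hom(\mathcal Q_a,\omega_{Y'})$ are torsion-free of rank one on $Y'$. Outside a finite set they are the restrictions of $aK$ and $(1-a)K+Y'$. If either had two independent sections, the resulting pencil on $S$ would contain a moving curve of $P$-degree $O(b^2)$, contrary to \eqref{curves}. By Serre duality, $\chi(\mathcal Q_a)\leq h^0+h^2\leq2$.

On the other hand, (C), \eqref{diff} and \eqref{small} give
$$\chi(\mathcal Q_a)=O(b^2)+\frac{(c_2(X')\cdot Y')}{12}+\sum_Q\frac{r_Q}2\sum_{l=0}^{j_Q-1}\psi_{r_Q}((a+l)u_Q),$$
where $Q$ runs over the baskets of the points $p\in Y'$ and $j_Q=j_p$. Average against $w$. Lemmas \ref{kernel} and \ref{c2} yield
$$\sum_{r_Q\nmid M}r_Q=O(1).$$
The index of a terminal point is the least common multiple of the indices in its basket. So there is a universal integer $N$ such that $NK$ and $NY'$ are Cartier along $Y'$. The numbers in \eqref{small} then lie in $N^{-2}\bZ$, and they vanish because $b$ is small. This gives $\beta(t)=0$, a contradiction.
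\end{proof}

\subsection{Back to the canonical model}

\begin{prop}\label{surfaces}
There is a universal $c_1>0$ such that, on every canonical model $Z$, all irreducible surfaces have canonical degree at least $c_1$, and so do all but finitely many irreducible curves.
\end{prop}

\begin{proof}
In Set-up \ref{setup}, put $a=\min\{\alpha,1/28\}$ and choose a rational $t\in[a/2,a)$. We claim that $t\beta(t)^2$ is universally bounded below. If $\alpha\geq1/28$, this follows from Proposition \ref{volume}. If $\alpha<1/28$, concavity on $(-\alpha,1/14]$ gives $\beta(s)\leq3\beta(t)$ for $-\alpha<s\leq0$. By \cite{EXPIII} and \eqref{integral},
$$1/1680\leq K_X^3\leq27\alpha\beta(t)^2\leq54\,t\beta(t)^2,$$
which proves the claim.

Since $t<\alpha$, concavity gives $\beta(0)\geq\beta(t)/2$. This bounds $(K_X^2\cdot Y)$ from below.

Let $G$ be a moving curve on $Y$, and denote its transform on $S$ by the same letter. By Lemma \ref{survive}, $K_X-tY$ is $\bQ$-linearly equivalent to an effective divisor not containing $Y$. So $t(Y\cdot G)\leq(K_X\cdot G)$. For divisible $l$, the free system $|l(K_{X_t}+tY_t)|$ corresponds to a subsystem of $|l(K_X+tY)|$ of which $Y$ is not a fixed component. Therefore
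$$(P\cdot G)\leq(K_X+tY)\cdot G\leq2(K_X\cdot G).$$
By Proposition \ref{moving} and the claim, $(K_X\cdot G)$ is universally bounded below.

Finally, curves of bounded degree on $Z$ are parametrized by a Chow variety of finite type. If infinitely many had degree below this bound, some one-parameter family of them would sweep out a surface, which is impossible.
\end{proof}

\section{Curves of small canonical degree}

By Proposition \ref{surfaces} and Lemma \ref{AS}, there is a universal $m_1$ such that $|m_1K_Z|$ is free and injective outside a closed subset of dimension at most one. Put $m_2=2m_1+2$. In this section $\Gamma\subset Z$ is an irreducible curve with
$$\epsilon:=(K_Z\cdot\Gamma)<1/m_2,$$
and its normalization $\tilde\Gamma$ has genus $g$.

For $q\in\tilde\Gamma$, let $o_q(m)\in\bQ_{\geq0}$ be the least intersection number at $q$ of $\tilde\Gamma$ with the divisor of a local section of $\OO_Z(mK_Z)$ not vanishing identically on $\Gamma$. The pull-back of $\OO_Z(mK_Z)$ to $\tilde\Gamma$, modulo torsion, is a line bundle $\mathcal L_m$ of degree $m\epsilon-\sum_qo_q(m)$.

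\subsection{The rationality of $\Gamma$}

\begin{prop}\label{rational}
We have $g=0$, and $\sum_qo_q(m)\leq1+m\epsilon$ for all $m\geq m_2$.
\end{prop}

\begin{proof}
As $\deg\mathcal L_{m_1}<1$, the sections of $m_1K_Z$ vanishing on $\Gamma$ have codimension at most one. By the choice of $m_1$, their base locus contains no surface. At the generic point $\eta$ of $\Gamma$, $Z$ is nonsingular or Du Val, so their base ideal has log canonical threshold at most $2$ there. By tie-breaking we obtain an effective $B\sim_\bQ\lambda K_Z$, with $\lambda<2m_1+1$, which near $\eta$ is log canonical and has a unique log canonical place $E$, with center $\Gamma$.

Take a log resolution $\pi:V\to Z$, and set $N=\pi^*((m-1)K_Z-B)$ and $D=K_V+\lceil N\rceil$. The sheaves $\pi_*\OO(D)\subset\pi_*\OO(D+E)$ are subsheaves of $\OO_Z(mK_Z)$. At $\eta$ they are $\mathcal I_\Gamma(mK_Z)$ and $\OO_Z(mK_Z)$. Since $R^1\pi_*\OO(D)=0$, their quotient is $\pi_*\OO_E(D+E)$. Hence, if $p:E\to\tilde\Gamma$ is the induced map, $\mathcal G=p_*\OO_E(D+E)$ is a line bundle which injects into $\mathcal L_m$.

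We have $(D+E)|_E=K_E+\{-N\}|_E+N|_E$, where $(E,\{-N\}|_E)$ is klt and $N|_E$ is the pull-back of an ample class on $\tilde\Gamma$. Koll\'ar's vanishing theorem \cite[Theorem 10.19]{Ko95} gives $H^1(\mathcal G\otimes\xi)=0$ for every line bundle $\xi$ of degree zero. Thus
$$2g-1\leq\deg\mathcal G\leq m\epsilon-\sum_qo_q(m).$$
Taking $m=m_2$ shows that $g=0$.
\end{proof}

\subsection{The case with $\Gamma\subset\Sing Z$}
Let $q\in\tilde\Gamma$ lie over a point of index $r$, and let $\tilde Z\to Z$ be the local index one cover. If $\varpi=\tau^r$ is a parameter at $q$, the branch lifts to an arc $\gamma(\tau)$ on $\tilde Z$. This arc is equivariant for a homomorphism $\mu_r\to\mu_r$. Through it, each semi-invariant function or form has a \emph{weight} in $\bQ/\bZ$, normalized so that $\tau$ has weight $1/r$. Let $\kappa_q$ be the weight of a generator of $\omega_{\tilde Z}$, and let $\rho_q\leq r$ be its order in $\bQ/\bZ$. Then
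\begin{equation}\label{cong}
o_q(m)\equiv-m\kappa_q,\qquad\epsilon\equiv-\sum_q\kappa_q\pmod\bZ.
\end{equation}

Suppose $r>6$. Then $\tilde Z$ is compound Du Val. Otherwise there would be a crepant divisor over its closed point \cite[Theorem 5.35]{KM98}. This would induce a crepant divisor over the point of $Z$, contrary to (F). The cover is \'etale over the generic point of $\Gamma$, so $\tilde Z$ is singular along $\gamma$. Thus $\tilde Z=\{f=0\}$ in a nonsingular $4$-fold with a $\mu_r$-action, with $f$ and the local coordinates $x_1,\dots,x_4$ semi-invariant. Let $a_j$ be the weight of $x_j$ and $e$ that of $f$, so that $\kappa_q=\sum a_j-e$. Put
$$d_q=\min_j\ord_\varpi x_j(\gamma)>0.$$

\begin{lem}\label{sign}
Assume $\Gamma\subset\Sing Z$ and $r>6$. Let $0<\delta\leq1/12$, and let $i\geq1$ be an integer with $id_q\leq\delta$ and $\|ia_j\|\leq\delta$ for all $j$. Then $\{i\kappa_q\}\leq6\delta$.
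\end{lem}

\begin{proof}
Say $d_q$ is attained by $x_1$, so $d_q\equiv a_1$. Make the finite substitution
$$x_1=\gamma_1(\tau),\qquad x_j=\gamma_j(\tau)+y_j\quad(j=2,3,4).$$
Choose $b_j\equiv ia_j$ with $|b_j-1|\leq\delta$. Let $v$ be the monomial valuation with $v(\tau)=i/r$ and $v(y_j)=b_j$. On a semi-invariant function of weight $a$, it takes a value congruent to $ia$. So on the quotient $W$ of the $4$-fold by $\mu_r$, it induces $k\ord_E$, where $k$ is a positive integer and $E$ is a divisor over the closed point.

The action is free in codimension one on $\tilde Z$, and hence also on the $4$-fold. So $(W,Z)$ has zero different, and the log discrepancy $A$ of $E$ for this pair satisfies
$$kA=id_q+b_2+b_3+b_4-v(f)\equiv i\kappa_q\pmod\bZ.$$
As $f$ and $df$ vanish along $\gamma$, we have $f\in(y_2,y_3,y_4)^2$. Thus $v(f)\geq2-2\delta$ and $kA\leq1+6\delta$. But $A\geq1$ by (G).
\end{proof}

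\begin{prop}\label{singular}
There is a universal $c_2>0$ such that $(K_Z\cdot\Gamma)\geq c_2$ for every irreducible curve $\Gamma\subset\Sing Z$.
\end{prop}

\begin{proof}
Suppose that there is a sequence of such pairs $(Z,\Gamma)$ with $\epsilon\to0$. By Proposition \ref{rational}, for each fixed $m\geq m_2$ we eventually have
\begin{equation}\label{two}
\sum_qo_q(m)\leq2.
\end{equation}

\textbf{Step 1.} \emph{For any choice of points $q$ with $\rho_q\to\infty$, we have $d_q\to0$.}

Otherwise $d_q\geq d>0$ along a subsequence. Each $o_q(m)$ is the order along $\gamma$ of a monomial in $x_1,\dots,x_4$. There are at most $R=\lceil1+2/d\rceil^4$ monomials of order at most $2$. So two of the numbers $o_q(m)$ with $m_2\leq m\leq m_2+R$ coincide. By \eqref{cong}, $\rho_q\leq R$, a contradiction.

\medskip
\textbf{Step 2.} \emph{The number of points $q$ with $\kappa_q\neq0$ is bounded.}

First, there is $0<\theta<1/(2m_2)$ such that eventually $\{-\kappa_q\}\geq\theta$ for all these points. If not, we can choose points along a subsequence with $0<\{-\kappa_q\}\to0$. Then $\rho_q\to\infty$ and $d_q\to0$. By Dirichlet's theorem, Lemma \ref{sign} applies with $\delta=1/12$ and some $i\leq12^4$. It gives $\{i\kappa_q\}\leq1/2$, whereas $\{i\kappa_q\}\to1$.

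It follows that each of these points has $\{-m\kappa_q\}\geq1/4$ for some $m$ with $m_2\leq m\leq m_2+\lceil1/\theta\rceil$. Indeed, if $\{-\kappa_q\}>1-\theta$, take $m=m_2$. Otherwise $\|\kappa_q\|\geq\theta$, and one of these multiples falls in $[1/4,3/4]$. Since $o_q(m)\geq\{-m\kappa_q\}$, summing \eqref{two} over this range proves the assertion.

\medskip
\textbf{Step 3.} Pass to a subsequence along which there are exactly $n$ such points, and each $\rho_q$ is either constant or tends to infinity. Put $\delta=1/(12(n+1))$. By simultaneous Dirichlet approximation, there is a bounded integer $i\geq1$, divisible by all the constant $\rho_q$, such that $\|ia_j\|\leq\delta$ for all the weights at the other points. By Step 1 and Lemma \ref{sign}, eventually $\{i\kappa_q\}\leq6\delta$ for every $q$. Hence, eventually,
$$0<i\epsilon+\sum_q\{i\kappa_q\}<1.$$
This number is an integer by \eqref{cong}, a contradiction.
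\end{proof}

\section{Proof of Theorems \ref{degree} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{degree}]
Take $c=\min\{c_1,c_2,1/m_2,1/1680\}$. Statements (1) and (2) follow from Proposition \ref{surfaces}, and (3) follows from Propositions \ref{rational} and \ref{singular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{degree}, $U$ is open, and every subvariety of positive dimension meeting $U$ has canonical degree at least $c$. Apply Lemma \ref{AS}.
\end{proof}

We record what this gives on minimal models.

\begin{cor}\label{minimal}
Let $X$ be a minimal projective $3$-fold of general type with canonical model $Z$, and let $m\geq m_0$. Then every fixed component of $|mK_X|$ is contracted to a point of $Z\setminus U$. In particular, $|mK_X|$ has no fixed part if $K_X$ is not numerically trivial on any surface.
\end{cor}

\begin{proof}
The system $|mK_X|$ is free over $U$. So a fixed component is a crepant divisor whose center lies in $Z\setminus U$. This center is contained in $\Sing Z$, and it is not a curve by Theorem \ref{degree}(3).
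\end{proof}

Our argument leaves the following questions open.

\begin{op}\label{problem}\
\begin{enumerate}
\item For a suitable universal $m$, can the remaining fixed components in Corollary \ref{minimal} be excluded?
\item Does Theorem \ref{degree}$(1)$ hold for divisors on canonical models of dimension at least $4$?
\end{enumerate}
\end{op}

\end{document}
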